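\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sig}{\operatorname{sig}}

\begin{document}

\title{The topological stable 4--genus of knots is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stable 4-genus of a knot $K$ is the limit of $g_4(nK)/n$. In the
locally flat category, we show that no algorithm computes it to
within any fixed additive error, and that no effectively enumerable
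family of lower bounds determines it. The number of copies of $K$
needed to come near the limit is not bounded by any computable
function of the crossing number. The first two results also hold for
the asymptotic number of $S^2\times S^2$ summands needed to stably
slice $nK$. The proof uses Casson--Gordon signatures to read a finite
action of a free group off an efficient surface, and applies the
undecidability theorem behind the refutation of the Aldous--Lyons
conjecture.
\end{abstract}

\maketitle

\section{Introduction}
A knot in the 3-sphere which bounds no disk in the 4-ball can be
helped in two ways. One can add handles to the disk, or one can add
$S^2\times S^2$ summands to the ball. Whether finitely many summands
suffice is a question of intersection theory. Schneiderman \cite{S}
answered it for links in all orientable 3-manifolds, and for a knot in
$S^3$ the only obstruction is the Arf invariant. Counting the handles
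or the summands is much harder, in part because neither count is
additive: a piece of one connected summand can cancel against a piece
of another. Livingston's \emph{stable 4-genus} \cite{Lv} is the genus
per copy that is left when a knot is allowed to cancel against
arbitrarily many copies of itself.

We will show that the patterns of cancellation which occur are rich
enough to simulate any Turing machine. In the locally flat category
this gives:
\begin{itemize}
 \item The stable 4-genus cannot be computed, even up to bounded error.
 \item No effective list of obstructions is sharp for the stable
 4-genus, even up to bounded error.
 \item The number of copies of a knot that must be taken before the
 cancellation appears has no computable bound.
\end{itemize}

Uncomputable invariants of 4-manifolds have been known since Markov
(see \cite{DKLR} for recent examples), and come from the word problem
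in the fundamental group. We have not found in the literature an
uncomputability theorem for a concordance invariant of classical
knots. Earlier work on the stable 4-genus has bounded or computed it
for particular knots, using signatures and Casson--Gordon invariants
\cite{Lv,I}. The source of undecidability used here is the theorem of
Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} on finite actions
of free groups, which strengthens $\mathrm{MIP}^*=\mathrm{RE}$
\cite{JNVWY}.

Manifolds and knots are oriented, and surfaces in 4-manifolds are
locally flat. The connected sum of $n$ copies of $K$ is written $nK$.
Knots are given to algorithms as diagrams.

\subsection{The stable 4-genus}
Let $g_4(K)$ be the least genus of a surface in $B^4$ bounded by $K$.
By subadditivity the limit
$$
g_{\st}(K):=\lim_{n\to\infty}\frac{g_4(nK)}{n}=\inf_n\frac{g_4(nK)}{n}
$$
exists. It is a seminorm on the rationalized concordance group
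\cite{Lv}.

\begin{thm}\label{thm:main}
Let $c>0$.
\begin{enumerate}
 \item No algorithm computes, for every knot $K$, a rational number
 within $c$ of $g_{\st}(K)$.
 \item Suppose an algorithm enumerates pairs $(K,b)$, with $b\in\Q$,
 all satisfying $b\leq g_{\st}(K)$. Then there is a knot $K$ for which
 every pair $(K,b)$ in the list has $b<g_{\st}(K)-c$.
\end{enumerate}
\end{thm}

Statement (2) applies to all the bounds that can be extracted from
Levine--Tristram and Casson--Gordon signatures, taken together with
any other effectively computable obstructions. It also applies to the
lower bounds provable in any sound, recursively axiomatized theory.

The next result concerns only the rate of convergence. It does not
depend on whether $g_4$ itself can be computed.

\begin{thm}\label{thm:rate}
There is no computable function $\phi$ such that every knot $K$ with
crossing number at most $m$ satisfies $g_4(nK)/n\leq g_{\st}(K)+1$ for
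some $n\leq\phi(m)$.
\end{thm}

\begin{rem}[The smooth category]
One step of the proof, Theorem~\ref{thm:CFT} below, depends on
Freedman's disk embedding theory. The argument therefore does not
decide whether the smooth stable 4-genus is computable. It also does
not produce a single knot whose stable 4-genus is a non-computable
real number.
\end{rem}

\subsection{Stable concordance}
For $K$ with Arf invariant zero, the \emph{stabilizing number}
$\sn(K)$ is the least $s$ such that $K$ bounds a null-homologous disk
in $B^4\#\,s(S^2\times S^2)$. Conway and Nagel \cite{CN} introduced it
as the quantitative form of the stable sliceness of \cite{S}, and
proved that $\sn(K)\leq g_4(K)$. So the limit
$\sn_{\st}(K):=\lim\sn(nK)/n$ satisfies
\begin{equation}\label{eq:sn-g}
\sn_{\st}(K)\leq g_{\st}(K).
\end{equation}

More generally, let $K$ lie in a ball in a closed 3-manifold $M$. As
in \cite{S}, consider disks bounded by $K\subset M\times\{0\}$ in
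$(M\times I)\#\,s(S^2\times S^2)$ which are homotopic rel boundary
into $M\times I$. Let $\sn^M(K)$ be the least $s$ for which there is
such a disk, and put $\sn^M_{\st}(K):=\lim\sn^M(nK)/n$.

\begin{cor}\label{cor:sn}
For knots with Arf invariant zero, both statements of
Theorem~\ref{thm:main} hold for $\sn_{\st}$, and for $\sn^M_{\st}$ in
every closed 3-manifold $M$.
\end{cor}

\subsection{From Turing machines to knots}
Theorem~\ref{thm:main} and Corollary~\ref{cor:sn} follow from a
reduction of the halting problem.

\begin{thm}\label{thm:reduction}
There is an algorithm which, given a Turing machine, produces a finite
list of knots $K_j$ with Arf invariant zero and rational numbers $b_j$
such that:
\begin{enumerate}
 \item If the machine halts, then $g_{\st}(K_j)<b_j$ for some $j$.
 \item If the machine does not halt, then $\sn_{\st}(K_j)\geq b_j+1$
 for all $j$.
\end{enumerate}
\end{thm}

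Each $K_j$ is a connected sum of \emph{tile knots}. A tile knot is
built from one knotted arc for each generator of a free group and one
for each inverse. Casson--Gordon signatures force an efficient surface
to cancel almost all of these arcs against mirror images in other
tiles. The pattern of cancellation is then a Schreier graph. Each tile
also carries curves which the surface has to kill, at the price of one
handle each. When a specified word closes up in the Schreier graph,
one of the curves along it dies as a consequence of the others, and a
handle is saved. In this way the genus counts the closed words.

The obstruction adapts Gilmer's genus bound \cite{G} and its version
for stabilizations in \cite{CN}. Infection by knots of large signature
is a standard way to exploit such bounds; see for instance \cite{Mi}.
Cancelling opposite infections along annuli appears in \cite{CD}. The
saved handles are realized by the infection theorem of Cochran, Friedl
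and Teichner \cite{CFT}, as extended to surfaces by Powell \cite{P}.

\section{Subgroup tests and tiles}\label{sec:tiles}
This section states the undecidability theorem that we use, and
translates it into linear algebra over $\F_3$. A \emph{line} is a
one-dimensional subspace, and a vector is \emph{on} a line if it spans
it.

\subsection{Subgroup tests}
Let $\Gamma$ be the free group on a finite nonempty set $S$, acting on
sets from the right. A \emph{test} consists of a finite set
$\cW\subset\Gamma\setminus\{1\}$ and a collection $\cA$ of subsets of
$\cW$. A point $x$ of a $\Gamma$-set \emph{passes} if
$\{w\in\cW: xw=x\}$ belongs to $\cA$, and otherwise \emph{fails}.

\begin{thm}[\cite{BCLV,BCV}]\label{thm:AL}
There is an algorithm which, given a Turing machine, produces $S$, a
test $(\cW,\cA)$ and a rational number $0<\kappa<1$ such that:
\begin{enumerate}
 \item If the machine halts, there is a nonempty finite $\Gamma$-set
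 in which every point passes.
 \item If it does not halt, then in every finite $\Gamma$-set $X$ at
 least $\kappa|X|$ points fail.
\end{enumerate}
\end{thm}

This is the second main theorem of \cite{BCLV} combined with the main
theorem of \cite{BCV}. A subgroup test is defined there as a
probability distribution on finitely many challenges. The conclusion
is that it has a perfect finitely described strategy if the machine
halts, and otherwise has sofic value at most $1-\kappa$. To get the
form above, let $\cW$ consist of the nontrivial words in the
challenges, and say that a point passes if its stabilizer passes every
challenge of positive probability.

Fix such a test. Let $r\geq1$ bound the lengths of the words in $\cW$,
and let $\Gamma_r$ be the ball of radius $r$ in $\Gamma$.

\subsection{Tiles}
Fix a set of $|\Gamma_{2r}|$ colors. A \emph{tile} is a coloring $f$
of $\Gamma_r$ such that
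\begin{itemize}
 \item $\{w\in\cW: f(w)=f(1)\}$ belongs to $\cA$, and
 \item for $w\in\cW$, we have $f(w)=f(1)$ if and only if
 $f(w^{-1})=f(1)$.
\end{itemize}
For $w\in\cW$ with reduced spelling $w_1\cdots w_{|w|}$, put
$p_i=w_1\cdots w_i$ and $q_i=w_{i+1}\cdots w_{|w|}$. The tile $f$ has
a \emph{corner} $(w,i)$ if $f(p_i^{-1})=f(q_i)$. The conditions for
$i=0$ and $i=|w|$ are equivalent, and we regard the index $i$ of a
corner as an element of $\Z/|w|$.

A \emph{label} is a triple $\lambda=(s,g,h)$, where
$s\in S\cup S^{-1}$ and $g,h$ are colorings of $\Gamma_{r-1}$. It is
\emph{positive} if $s\in S$ and \emph{negative} otherwise. Its
\emph{reverse} is $\bar\lambda=(s^{-1},h,g)$. A tile $f$ has one
\emph{port} for each $s\in S\cup S^{-1}$, with label $(s,g,h)$ where
$g(p)=f(p)$ and $h(p)=f(sp)$. The label of a port $e$ is written
$\lambda_e$.

A \emph{step} is a pair $\theta=(w,i)$ with $w\in\cW$ and
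$1\leq i\leq|w|$. It \emph{leaves through} $\lambda=(s,g,h)$ if
$w_i=s$ and $g(p_{i-1}^{-1})=h(q_i)$. It \emph{enters through}
$\lambda$ if it leaves through $\bar\lambda$. Let
$\St(\lambda)=\St(\bar\lambda)$ be the set of steps which do one or
the other.

By substitution, the step $(w,i)$ leaves through the port $w_i$ of a
tile exactly when the tile has the corner $(w,i-1)$. It enters through
the port $w_i^{-1}$ exactly when the tile has the corner $(w,i)$. So a
port $e$ and a step $\theta\in\St(\lambda_e)$ determine a corner
$c(e,\theta)$ of the same tile. Every corner arises from exactly two
such pairs, one entering and one leaving.

A \emph{family} $X$ is a finite indexed collection of tiles
$(f_x)_{x\in X}$, with repetitions allowed. Summing over all corners
$c=(w_c,i_c)$ of all of its tiles, define
$$
\beta(X):=\sum_c\Bigl(1-\frac1{|w_c|}\Bigr),\qquad
\gamma(X):=|S||X|+\sum_c\frac1{|w_c|}.
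$$
Summing over all ports gives
\begin{equation}\label{eq:count}
\sum_e\bigl(1+|\St(\lambda_e)|\bigr)=2\beta(X)+2\gamma(X).
\end{equation}

\subsection{The tiles of an action}\label{subsec:perfect}
Let $X$ be a finite $\Gamma$-set in which every point passes. Color
$X$ greedily so that distinct points at distance at most $2r$ get
different colors, and let $f_x(p)$ be the color of $xp$. For
$p,p'\in\Gamma_r$ we have $f_x(p)=f_x(p')$ if and only if $xp=xp'$. So
each $f_x$ is a tile, and $X$ becomes a family.

The port $e=(x,s)$ is paired with $\bar e=(xs,s^{-1})$, and
$\lambda_{\bar e}=\bar\lambda_e$. The tile $f_x$ has the corner
$(w,i)$ exactly when $w$ fixes $xp_i^{-1}$. Hence the corners fall
into \emph{cycles}, one for each $z\in X$ and $w\in\cW$ with $zw=z$.
Such a cycle consists of the $|w|$ corners $(w,i)$ at the points
$zp_i$. Consecutive corners are $c(e,\theta)$ and $c(\bar e,\theta)$
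for a pair of ports $e,\bar e$ and a step $\theta$. In particular
\begin{equation}\label{eq:cycles}
\beta(X)=\sum_{\text{cycles}}(|w|-1).
\end{equation}

\subsection{Recovering an action}
In the other direction, we will be given a family with no pairing of
its ports.

\begin{defn}
Let $U$ be a vector space over $\F_3$, spanned by vectors $u_e$ and
$v_c$ indexed by the ports and the corners of a family $X$. The
vectors are \emph{balanced} if the following holds for every label
$\lambda$, every $\theta\in\St(\lambda)$ and every line $\ell$. For
each of the three functions
$$
\text{(a)}\ \ e\mapsto u_e,\qquad
\text{(b)}\ \ e\mapsto v_{c(e,\theta)},\qquad
\text{(c)}\ \ e\mapsto u_e+v_{c(e,\theta)},
$$
the number of ports labelled $\lambda$ with value on $\ell$ equals the
number of ports labelled $\bar\lambda$ with value on $\ell$. (For (a)
no step $\theta$ is involved.)
\end{defn}

\begin{lem}\label{lem:action}
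If the vectors are balanced, then there is an action of $\Gamma$ on
the set $X$ in which at most $4|\Gamma_r|\,(\gamma(X)-\dim U)$ points
fail.
\end{lem}

\begin{proof}
Call a member of a list of vectors \emph{isolated} if it is nonzero
and no other member is on the same line. If $m$ vectors span a space
of dimension $m-d$, then they occupy at least $m-d$ lines, so at most
$2d$ of them are not isolated.

\textbf{Two deficits.} Let $n_{w,i}$ be the number of corners $(w,i)$
in the family. Sum condition (b) over the labels through which the
step $(w,i)$ leaves. This shows that the vectors of the corners
$(w,i-1)$ and those of the corners $(w,i)$ occupy the same lines. So
they span a subspace $U_w$ which does not depend on $i$, and
$\dim U_w\leq n_{w,i}$ for all $i$. Put $U'=\sum_wU_w$. By (a), the
quotient $U/U'$ is spanned by the vectors of the $|S||X|$ positive
ports. The numbers
$$
d_1:=|S||X|-\dim U/U',\qquad
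d_2:=\sum_w\frac1{|w|}\sum_i(n_{w,i}-\dim U_w)
$$
are therefore non-negative, and $d_1+d_2\leq\gamma(X)-\dim U$.

\textbf{Pairing the ports.} Call a port \emph{good} if its image in
$U/U'$ is isolated among those of the ports of the same sign. By (a),
each line of $U/U'$ carries equally many positive and negative ports.
So at most $4d_1$ ports are not good, and each good port $e$ shares
its line in $U/U'$ with a unique port $\bar e$ of the opposite sign,
which is also good. By (a) again, $\lambda_{\bar e}=\bar\lambda_e$ and
$u_{\bar e}=\epsilon u_e$ with $\epsilon=\pm1$.

Let $e$ be good and $\theta\in\St(\lambda_e)$. The vector
$u_e+v_{c(e,\theta)}$ is nonzero. By (c) there is a port $e'$ labelled
$\bar\lambda_e$ with
$$
u_{e'}+v_{c(e',\theta)}=\epsilon'\bigl(u_e+v_{c(e,\theta)}\bigr),
\qquad\epsilon'=\pm1.
$$
Reducing modulo $U'$ shows that $e'=\bar e$ and $\epsilon'=\epsilon$.
Hence
\begin{equation}\label{eq:transport}
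v_{c(\bar e,\theta)}=\pm v_{c(e,\theta)}.
\end{equation}

For $s\in S$ and $e=(x,s)$ good, let $xs$ be the index of the tile
containing $\bar e$. This is a partial injection of $X$. Extending it
arbitrarily to a permutation, for each $s$, defines the action.

\textbf{Counting failures.} Call $x$ \emph{regular} if all ports at
the points $xp$, for $p\in\Gamma_r$, are good. At most
$4|\Gamma_r|d_1$ points are not regular. Let $x$ be regular. Paired
ports have reverse labels, so induction on the length of $p$ gives
$f_x(p)=f_{xp}(1)$ for $p\in\Gamma_r$. Thus $xw=x$ implies
$f_x(w)=f_x(1)$.

Conversely, suppose that $f_x(w)=f_x(1)$ for some $w\in\cW$. Then
$f_x$ has the corner $(w,0)$. Applying \eqref{eq:transport} to the
steps of $w$ in turn, we find that $f_{xw}$ has a corner $(w,0)$ with
the same vector up to sign. So $xw=x$, provided the vector at $x$ is
isolated among those of the corners $(w,0)$. The number of exceptions,
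over all $w$, is at most
$$
\sum_w2(n_{w,0}-\dim U_w)\leq2rd_2.
$$
Every other regular point has
$\{w:xw=x\}=\{w:f_x(w)=f_x(1)\}\in\cA$, and so passes. Since
$2r\leq4|\Gamma_r|$, the lemma follows.
\end{proof}

\section{Tile knots}\label{sec:knots}
This section associates a knot to each tile, after recalling the
effect of infection on Casson--Gordon signatures.

\subsection{Casson--Gordon signatures}\label{subsec:CG}
Let $H(K)$ be the first homology of the double branched cover of $K$,
and let $\mu$ be a meridian. Lifting loops defines a homomorphism
$g\mapsto[g]$ from the commutator subgroup of the knot group onto
$H(K)$, with $[\mu g\mu^{-1}]=-[g]$. Since
$[g\mu g^{-1}\mu^{-1}]=2[g]$ and $H(K)$ has odd order, every element
of $H(K)$ equals $[\nu\mu^{-1}]$ for some conjugate $\nu$ of $\mu$. An
unbased curve $\eta$ having linking number zero with $K$ has a class
$[\eta]$ defined up to sign.

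For a character $\chi\colon H(K)\to\F_3$, write $\sig(K,\chi)$ for the
Casson--Gordon signature $\sigma_1\tau(K,\chi)$ of \cite{CG}. It can
be computed as follows. Let $M_2$ be the double cover of the
zero-surgery on $K$. Let $V$ be a compact 4-manifold bounded by $M_2$
over which the map $H_1(M_2)\to\Z\times\Z/3^m$, given by the infinite
cyclic cover and by $\chi$, extends for some $m$. Take the
intersection form of $V$ with coefficients in $\Q(\zeta)(t)$, where
$\zeta=e^{2\pi i/3^m}$. Then $\sig(K,\chi)$ is the averaged signature
of this form at $t=1$, minus the signature of $V$.

Let $K$ be obtained from $R$ by \emph{infection} with a knot $J$ along
an unknotted curve $\eta$ having linking number zero with $R$. That
is, a neighborhood of $\eta$ is replaced by the exterior of $J$,
exchanging meridian and longitude. The Alexander polynomial is
unchanged, and $H(K)$ is identified with $H(R)$. Litherland \cite{Li}
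showed that $\sig$ is additive under connected sum, and that
$$
\sig(K,\chi)=\sig(R,\chi)+2\sigma_J(\omega^{\chi[\eta]}),
\qquad\omega=e^{2\pi i/3},
$$
where $\sigma_J$ is the Levine--Tristram signature and
$\sigma_J(1)=0$. For $a\in\Z$, let $J_a$ be the connected sum of $|a|$
trefoils of the handedness which gives $\sigma_{J_a}(\omega)=2a$. We
say that a curve infected by $J_a$ has \emph{weight} $a$. It
contributes $4a$ to $\sig(K,\chi)$ if $\chi[\eta]\neq0$, and nothing
otherwise.

A trefoil has $H\cong\F_3$. Fix an integer $c_0$ bounding $|\sig|$ for
both trefoils and all characters to $\F_3$.

\subsection{Constants}\label{subsec:constants}
Infection curves will be sorted into \emph{types}. There is one
\emph{corner type}. Each positive label $\lambda$ gives one more type,
called $\lambda$. Each $\theta\in\St(\lambda)$ gives two more, called
$(\lambda,\theta)$ and $(\lambda,\theta)'$. Number the types
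$0,\ldots,N_0-1$, and put
\begin{gather*}
\delta=\frac{\kappa}{4|\Gamma_r|},\qquad
k=\Bigl\lceil\frac{2(|S|+2)}{\delta}\Bigr\rceil,\qquad
T_0=2|S|+5r|\cW|,\qquad
\varepsilon=\frac{\delta}{6T_0},\\
Q=\lceil1/\varepsilon\rceil,\qquad
\rho=\varepsilon Q^{-N_0},\qquad
L=\Bigl\lceil\frac{3(c_0+1)}{\rho\varepsilon}\Bigr\rceil.
\end{gather*}
A curve of type number $j$ will have weight $LQ^j$ or $-LQ^j$.

\subsection{Port arcs}
We draw knots as long knots which follow the $x$-axis outside some
balls centered on it. Fundamental groups are based far above the axis,
using vertical paths to the tops of the balls.

Let $\lambda$ be a positive label. In a ball $B$, take the arc which
represents a connected sum of $k(1+|\St(\lambda)|)$ right-handed
trefoils. Name a basis of its group $H$ as follows:
$$
u^a,\quad y^a_\theta\qquad(1\leq a\leq k,\ \theta\in\St(\lambda)).
$$
We call $a$ the \emph{layer}. In the complement of the arc, choose
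curves having linking number zero with it and classes
$$
u^a,\qquad y^a_\theta,\qquad u^a+y^a_\theta.
$$
Give them the types $\lambda$, $(\lambda,\theta)$ and
$(\lambda,\theta)'$ respectively. After crossing changes among
themselves, these curves form an unlink in $B$. Infect along them with
the positive weights of their types, and call the resulting arc
$\alpha_\lambda$. In $\pi_1(B\setminus\alpha_\lambda)$, choose
conjugates $\nu^a_\theta$ of $\mu$ with
$[\nu^a_\theta\mu^{-1}]=y^a_\theta$.

Define $\alpha_{\bar\lambda}$ by reflecting $\alpha_\lambda$ in the
plane through the center of $B$ perpendicular to the axis, and
reversing its orientation. The reflection identifies the two
fundamental groups and preserves $\mu$. We use it to transfer the
names $u^a$, $y^a_\theta$ and $\nu^a_\theta$, and the types of the
curves. The curves of $\alpha_{\bar\lambda}$ have negative weights.

\subsection{The knot of a family}
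For a tile $f$, place one ball $B_e$ on the axis for each port $e$,
and insert the arc $\alpha_{\lambda_e}$ in it. Call this knot $R_f$.
Write $\nu^a_{e,\theta}$ for the element $\nu^a_\theta$ in the ball
$B_e$, and similarly for $u^a_e$ and $y^a_{e,\theta}$.

Let $c$ be a corner of $f$, with entering pair $(e,\theta)$ and
leaving pair $(e',\theta')$. For each layer $a$, choose a \emph{corner
curve} $\eta^a_c$ in the free homotopy class of
\begin{equation}\label{eq:corner}
\nu^a_{e,\theta}\,(\nu^a_{e',\theta'})^{-1}.
\end{equation}
It has linking number zero with $R_f$, and its class is
$\pm(y^a_{e,\theta}-y^a_{e',\theta'})$. Arrange by crossing changes
among themselves that the corner curves form an unlink. Infect along
all of them with the positive weight of the corner type. The result is
the \emph{tile knot} $K_f$.

A diagram of $K_f$ can be produced effectively from the test. The
Alexander polynomial of $K_f$ is an even power of that of the trefoil,
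by \eqref{eq:count}, so its Arf invariant is zero.

For a family $X$, let $R(X)$ and $K(X)$ be the connected sums of the
$R_{f_x}$ and of the $K_{f_x}$, placed one after another along the
axis. Thus $K(X)$ is obtained from $R(X)$ by infection along all the
corner curves. Finally put
$$
b(X):=k\beta(X)+(|S|+1)|X|,
$$
which is additive in $X$.

\section{Proofs of the theorems}\label{sec:proofs}
This section deduces the results of the introduction from two
propositions, which are proved in Sections~\ref{sec:upper}
and~\ref{sec:lower}.

\begin{prop}\label{prop:upper}
If $X$ is the family of a finite action in which every point passes,
then $g_4(K(X))\leq b(X)-|X|$.
\end{prop}

\begin{prop}\label{prop:lower}
Let $X$ be any nonempty family. If $\sn(K(X))<b(X)+|X|$, then $\Gamma$
has an action on $k|X|$ points in which fewer than $\kappa k|X|$
points fail.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:reduction}}
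Given a machine, form the test of Theorem~\ref{thm:AL}. Let $N$ be the
number of tiles. If $N=0$ the machine does not halt, and we output the
empty list. Otherwise compute an integer $G$ such that, for every tile
$f$, we have $b(f)\leq G$ and $K_f$ has a Seifert surface of genus at
most $G$. Put $q=2NG+N$. Output the pairs $(K(Y),b(Y))$ for all
families $Y$ with $2NG<|Y|\leq q$.

Suppose the machine does not halt. For every $n\geq1$, apply
Proposition~\ref{prop:lower} to the union of $n$ copies of $Y$. By
Theorem~\ref{thm:AL}(2) this gives
$\sn(nK(Y))\geq n(b(Y)+|Y|)$. Hence $\sn_{\st}(K(Y))\geq b(Y)+1$.

Suppose the machine halts, and let $X$ be the family of a nonempty
action in which every point passes. Let $n_f$ be the multiplicity of
$f$ in $X$. Write $qn_f/|X|=m_f+r_f$ with $m_f$ an integer and
$0\leq r_f<1$. The family $Y$ with multiplicities $m_f$ has
$q-N<|Y|\leq q$, so it is on the list. In the rationalized concordance
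group,
$$
K(Y)=\frac q{|X|}K(X)-\sum_fr_fK_f.
$$
By Proposition~\ref{prop:upper} and the seminorm property,
\begin{align*}
g_{\st}(K(Y))&\leq\sum_f(m_f+r_f)(b(f)-1)+NG\\
&\leq b(Y)-|Y|+2NG<b(Y).\qquad\qed
\end{align*}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that an enumeration as in (2) contains, for every $K$, a pair
$(K,b)$ with $b\geq g_{\st}(K)-c$. Fix an integer $m>c$. Given a
machine, form the list of Theorem~\ref{thm:reduction}, and wait until
the enumeration has produced, for every $j$, a pair $(mK_j,b)$ with
$b>mb_j$.

If the machine halts, this never happens. If it does not halt, then
$g_{\st}(mK_j)\geq mb_j+m$ for all $j$ by \eqref{eq:sn-g}, so it does
happen. The non-halting machines would therefore be recursively
enumerable, which is false. This proves (2).

Subtracting $c$ from the output of an algorithm as in (1) would give
lower bounds within $2c$ of $g_{\st}$, contradicting (2). \qed

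\subsection{Proof of Theorem~\ref{thm:rate}}
Suppose that $\phi$ exists. Given a machine, use it to compute one
number $n_0$ which serves for all the knots $K(Y)$ in the list above.
If the machine halts, then for some listed $Y$ and some $n\leq n_0$,
$$
\sn(nK(Y))\leq g_4(nK(Y))<n(b(Y)+1)\leq n(b(Y)+|Y|).
$$
By Proposition~\ref{prop:lower}, there is an action on at most $kn_0q$
points in which the proportion of failing points is less than
$\kappa$. If the machine does not halt, there is no such action. A
finite search would therefore decide the halting problem. \qed

\subsection{Proof of Corollary~\ref{cor:sn}}
By \eqref{eq:sn-g}, both statements of Theorem~\ref{thm:reduction}
hold for $\sn_{\st}$. So the proof of Theorem~\ref{thm:main} applies
to it. It remains to see that $\sn^M_{\st}=\sn_{\st}$.

A null-homologous disk in $B^4\#\,s(S^2\times S^2)$ is homotopic rel
boundary into $B^4$, so $\sn^M\leq\sn$. For the other direction, write
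$M$ as the connected sum of copies of $S^1\times S^2$ and a manifold
$M'$ with no non-separating sphere. Each $S^1\times S^2$ embeds in
$S^4$. The manifold $M'$ bounds a 2-handlebody with even framings,
whose double is $\#\,m(S^2\times S^2)$ for some $m$. Taking connected
sums embeds $M\times I$ in $\#\,m(S^2\times S^2)$ so that all
spherical classes of $M$ become null-homologous. Remove a 4-ball which
meets $M\times I$ in the 3-ball containing $K$. This shows that
$\sn(K)\leq\sn^M(K)+m$, with $m$ independent of $K$. \qed

\section{Surfaces from actions}\label{sec:upper}
This section proves Proposition~\ref{prop:upper}. We build a smooth
surface for $R(X)$ in whose complement all the corner curves are
null-homotopic, and then apply the following result.

\begin{thm}[{\cite[Theorem~1.5]{CFT}, \cite[Theorem~1.7]{P}}]\label{thm:CFT}
Let a knot $R$ bound a surface $F\subset B^4$ of genus $g$. Let
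$\eta_1,\ldots,\eta_m$ be an unlink in $S^3$, disjoint from $R$, whose
components are null-homotopic in $B^4\setminus F$. Then any knot
obtained from $R$ by infection along the $\eta_i$ with arbitrary knots
has $g_4\leq g$.
\end{thm}

The cited theorems allow infection by a string link whose Milnor
invariants vanish up to a length depending on the null-homotopies. In
our case the closure of the string link is a split union of knots, so
all of its Milnor invariants vanish. The construction changes $B^4$
only near the immersed null-homotopies, and does not require $F$ to
have minimal genus.

Let $X$ be as in subsection~\ref{subsec:perfect}, with its pairing
$e\leftrightarrow\bar e$ of the $2|S||X|$ ports.

\subsection{Cancelling the port arcs}
For each port $e$, perform a saddle move on $R(X)$ along a short band
passing underneath $B_e$. This splits off the closure $C_e$ of the arc
in $B_e$, lying in a slightly larger ball $B_e^+$. The saddles miss
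the balls $B_e$ and the vertical base paths. What remains of $R(X)$ is
an unknot, split from the $B^+_e$ and the base paths. Cap it off with
a disk.

The pairs $(B^+_e,C_e)$ and $(B^+_{\bar e},C_{\bar e})$ are reversed
mirror images. In the remaining 4-ball, join $B^+_e$ to $B^+_{\bar e}$
by a thickened arc $B^+_e\times I$, with the far end attached by the
reflection. These thickened arcs can be taken disjoint. Each contains
an annulus $C_e\times I$. Altogether we have a connected surface
$F_0$, bounded by $R(X)$, with $\chi(F_0)=1-2|S||X|$. Its genus is
$|S||X|$.

Consider the loop which follows the base path to the top of $B_e^+$,
runs along the top of $B_e^+\times I$, and returns by the base path of
$B^+_{\bar e}$. It lies in the remaining 4-ball, outside the interiors
of the thickened arcs. That region is simply connected and misses
$F_0$, so the loop is null-homotopic in $B^4\setminus F_0$. It follows
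that
\begin{equation}\label{eq:identify}
\nu^a_{e,\theta}=\nu^a_{\bar e,\theta}
\quad\text{in }\pi_1(B^4\setminus F_0)
\end{equation}
for all $e$, $\theta$ and $a$.

\subsection{Killing the corner curves}
Let $\nu$ and $\nu'$ be conjugates of the oriented meridian of a
surface, represented by lassos. The two tails form an arc with its
ends on the surface. Attaching an orientable tube along this arc
raises the genus by one, and replaces the group of the complement by
its quotient by the relation $\nu=\nu'$ \cite{B}.

Fix a layer $a$ and a cycle of corners belonging to a word $w$. Each
of its $|w|$ steps crosses a pair of ports. By \eqref{eq:identify},
the $i$th step determines a single conjugate $z_i$ of the meridian in
$\pi_1(B^4\setminus F_0)$. By \eqref{eq:corner}, the corner curves of
the cycle represent
$$
z_1z_2^{-1},\quad z_2z_3^{-1},\quad\ldots,\quad z_{|w|}z_1^{-1}.
$$
Attaching $|w|-1$ tubes makes all the $z_i$ equal, and so kills all
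$|w|$ of these curves.

Do this for every cycle and every layer. By \eqref{eq:cycles}, the
resulting surface has genus $|S||X|+k\beta(X)=b(X)-|X|$. Every corner
curve is null-homotopic in its complement. Theorem~\ref{thm:CFT} now
gives Proposition~\ref{prop:upper}. \qed

\section{Actions from stable slice disks}\label{sec:lower}
This section proves Proposition~\ref{prop:lower}. The argument rests
on two lemmas, whose proofs come last.

\subsection{Proof of Proposition~\ref{prop:lower}}
Put $n=|X|$, $K=K(X)$ and $s=\sn(K)$. By the hypothesis and the choice
of $k$,
\begin{equation}\label{eq:s}
s<k\beta(X)+\tfrac12k\delta n.
\end{equation}
Let $X^k$ be the family with one copy of $X$ for each layer. From now
on the layer is absorbed into the port, so that $H(K)$ has a basis
$u_e$, $y_{e,\theta}$ with $e$ ranging over the ports of $X^k$. By
\eqref{eq:count} its dimension is $D=2k(\beta(X)+\gamma(X))$. Since
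$\gamma(X)\geq n$, we have $s\leq D/2$.

Let $T$ be the total number of infection curves used in building $K$
from trefoils. In one layer, a tile with $m$ corners has $2|S|+4m$
curves in its ports and $m$ corner curves. As $m\leq r|\cW|$, we get
$D\leq T\leq T_0kn$.

Lemma~\ref{lem:CG} provides a subspace $P\subset H(K)$ with
$\dim H(K)/P\geq D/2-s$, such that $|\sig(K,\chi)|\leq8s$ whenever
$\chi$ vanishes on $P$. The $D$ underlying trefoils contribute at most
$c_0D$ to $|\sig(K,\chi)|$. Write $a(\eta)$ for the weight of $\eta$.
By subsection~\ref{subsec:CG}, all such $\chi$ satisfy
$$
\Bigl|\sum_{\chi[\eta]\neq0}a(\eta)\Bigr|
\leq\frac{8s+c_0D}4\leq(c_0+1)T.
$$
Apply Lemma~\ref{lem:balance} to the classes of the curves in
$H(K)/P$. It gives a quotient $U$ of $H(K)/P$ in which, on each line,
each type occurs equally often with positive and with negative weight.
Moreover, by \eqref{eq:s} and the inequality
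$3\varepsilon T\leq\frac12k\delta n$,
\begin{equation}\label{eq:dimU}
\dim U\geq D/2-s-3\varepsilon T>k\gamma(X)-k\delta n.
\end{equation}

All corner curves have positive weight, so their classes vanish in
$U$. Hence the two elements $y_{e,\theta}$ belonging to a corner $c$
have the same image $v_c\in U$. The images of the $u_e$, together with
the $v_c$, span $U$. For the types $\lambda$, $(\lambda,\theta)$ and
$(\lambda,\theta)'$, the positive curves lie in the ports labelled
$\lambda$ and the negative curves in the ports labelled $\bar\lambda$.
So these vectors are balanced for the family $X^k$.

By Lemma~\ref{lem:action} and \eqref{eq:dimU}, there is an action on
$X^k$ in which fewer than $4|\Gamma_r|k\delta n=\kappa kn$ points
fail. \qed

\subsection{Lemmas}
The first lemma is a variant of the bounds in \cite{G,CN}. We give the
proof because the exact coefficient of $s$ in the dimension estimate
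is needed.

\begin{lem}\label{lem:CG}
Suppose that $H(K)\cong\F_3^D$, and that $K$ bounds a null-homologous
disk in $B^4\#\,s(S^2\times S^2)$. Then there is a subspace
$P\subset H(K)$ with $\dim H(K)/P\geq D/2-s$ such that
$|\sig(K,\chi)|\leq8s$ for every $\chi\colon H(K)\to\F_3$ vanishing on
$P$.
\end{lem}

\begin{proof}
The disk has a normal bundle \cite{FQ}. Let $W$ be its exterior, whose
boundary is the zero-surgery $M_K$, and let $\mu\subset W$ be a
meridian. The group $H_i(W,\mu;\Z)$ is $\Z^{2s}$ for $i=2$ and zero
otherwise. In particular $W$ has Euler characteristic $2s$. Let $W_2$
be the double cover of $W$. By the mod 2 transfer sequence, the
homology of $W_2$ relative to the preimage of $\mu$ vanishes mod 2
outside degree two. So $b_1(W_2)=1$, $b_3(W_2)=0$ and $b_2(W_2)=4s$.

\textbf{The dimension estimate.} Use coefficients in $\Z_{(3)}$, with
the meridian acting by $-1$. These homology groups are the
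$(-1)$-eigenspaces for the double cover. Thus $H_1(W)$ is finite,
$H_2(W)$ has rank $2s$, and $H_1(M_K)=H(K)$. Also $H_0(M_K)=0$ and
$H_2(M_K)\cong H^1(M_K)=0$. We get an exact sequence
$$
0\to H_2(W)\to H_2(W,M_K)\to H(K)\to H_1(W)\to H_1(W,M_K)\to0.
$$
Let $P$ be the kernel of $H(K)\to H_1(W)$.

By duality and universal coefficients, the torsion subgroups of
$H_2(W,M_K)$ and $H_2(W)$ have orders $|H_1(W)|$ and $|H_1(W,M_K)|$.
The ratio of these orders is $|H(K)/P|$. Let $E$ be the cokernel of
the injection induced by $H_2(W)\to H_2(W,M_K)$ on the free quotients,
which both have rank $2s$. By the snake lemma, $E$ is a quotient of
$P$, and $|P|=|H(K)/P|\cdot|E|$. So $E$ is an $\F_3$-vector space of
dimension at most $2s$, and
$$
D=2\dim H(K)/P+\dim E\leq2\dim H(K)/P+2s.
$$

\textbf{The signature estimate.} A character vanishing on $P$ extends
to a homomorphism from the finite group $H_1(W)$ to $\Z/3^m$, for some
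$m$. Composing with the projection to the $(-1)$-eigenspace extends it
over $W_2$. So $W_2$ computes $\sig(K,\chi)$. Its ordinary signature
has absolute value at most $4s$.

It remains to bound the rank of the twisted form. Specializing the
coefficients of a finite free chain complex can only increase the
dimensions of its homology groups. Since $H_i(W,\mu;\F_3)=0$ for
$i\neq2$, and $\mu$ is acyclic over $\F_3(t)$, we have
$H_i(W;\F_3(t))=0$ for $i\neq2$. The twisted chain complex of $W_2$ is
defined over $\Z[\zeta][t^{\pm2}]$. Modulo $1-\zeta$, it reduces to
the chain complex of the infinite cyclic cover of $W$ with
coefficients in $\F_3$. Hence its homology over the field of fractions
also vanishes outside degree two. In degree two its dimension is the
Euler characteristic $4s$ of $W_2$. The twisted signature therefore
has absolute value at most $4s$, and $|\sig(K,\chi)|\leq8s$.
\end{proof}

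The second lemma uses the constants of
subsection~\ref{subsec:constants}. Its proof averages against a
product measure, as with the Riesz products of harmonic analysis.

\begin{lem}\label{lem:balance}
Let $\xi_1,\ldots,\xi_T$ be vectors in a finite-dimensional space $V$
over $\F_3$. Suppose that each has a type $j\in\{0,\ldots,N_0-1\}$ and
a weight $a_i=\pm LQ^j$, and that
$$
\Bigl|\sum_{\chi(\xi_i)\neq0}a_i\Bigr|\leq(c_0+1)T
\qquad\text{for all }\chi\in V^*.
$$
Then there is a subspace $Z$ of dimension at most $3\varepsilon T$
such that, on each line of $V/Z$, each type occurs equally often with
positive and with negative weight.
\end{lem}

\begin{proof}
For a line $\ell$ of $V$, choose a generator $\xi_\ell$, and let
$a(\ell)$ be the total weight of the $\xi_i$ on $\ell$. It is a
multiple of $L$, and $\sum_\ell|a(\ell)|\leq LQ^{N_0}T$.

Let $\Phi(\chi)$ be the sum in the hypothesis. The indicator function
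of the nonzero elements $x\in\F_3$ is
$\frac23(1-\operatorname{Re}\omega^x)$. So the mean of $\Phi$ over
$V^*$ is $\frac23\sum_\ell a(\ell)$, and
$$
\Psi(\chi):=\sum_\ell a(\ell)\operatorname{Re}\omega^{\chi(\xi_\ell)}
=\tfrac32\bigl(\operatorname{mean}\Phi-\Phi(\chi)\bigr).
$$
Hence $|\Psi|\leq3(c_0+1)T$.

Let $Z_1$ be the span of the lines with $a(\ell)\neq0$. Choose
$\ell_1,\ldots,\ell_d$ among them whose generators form a basis of
$Z_1$. The function $\Psi$ depends only on the values
$\chi(\xi_{\ell_i})$. Choose these values independently at random.
With $\rho_i=\rho\operatorname{sign}a(\ell_i)$, take the $i$th value
to be $0$ with probability $(1+2\rho_i)/3$, and each of $\pm1$ with
probability $(1-\rho_i)/3$. Then $\omega^{\pm\chi(\xi_{\ell_i})}$ has
expectation $\rho_i$.

The generator of any other line in $Z_1$ involves at least two basis
vectors. For such a line, the expectation of $\omega^{\chi(\xi_\ell)}$
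has absolute value at most $\rho^2$. Taking the expectation of $\Psi$
gives
$$
3(c_0+1)T\geq\rho Ld-\rho^2LQ^{N_0}T.
$$
By the choice of $\rho$ and $L$, it follows that
$d\leq2\varepsilon T$.

At most $T/Q\leq\varepsilon T$ lines carry $Q$ or more of the $\xi_i$.
Let $Z$ be the span of these lines and $Z_1$, so that
$\dim Z\leq3\varepsilon T$. Consider a line $\ell\not\subset Z$. Let
$m_j$ be the number of positive vectors of type $j$ on $\ell$, minus
the number of negative ones. Then $|m_j|<Q$ and
$\sum_jm_jQ^j=a(\ell)/L=0$. Reducing modulo successive powers of $Q$
shows that every $m_j$ is zero. The vectors whose images are on a
given line of $V/Z$ are exactly those on some collection of such lines
$\ell$. Summing over that collection proves the lemma.
\end{proof}

\end{document}
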